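\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\la}{\lessapprox}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fw}{\mathfrak w}
\newcommand{\ain}{a_{\rm in}}
\newcommand{\aout}{a_{\rm out}}
\allowdisplaybreaks

\begin{document}
\title{Late-time asymptotics for the wave equation on Kerr spacetimes, uniformly up to extremality}
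\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the leading-order late-time behaviour of scalar waves on all Kerr black holes $|a|\le M$, with remainder estimates that are uniform in $a$. No symmetry of the solution is assumed. In bounded spatial regions the solution is the sum of Price's tail $\tau^{-3}$ and an explicit oscillating tail generated in the throat of the black hole. Up to the time $\kappa^{-1}$, where $\kappa$ is the surface gravity, the throat tail has size $\tau^{-1/2}$ on the event horizon and $\tau^{-1}$ away from it. Afterwards it decays rapidly. Consequently, for generic data, Price's law sets in at time $\kappa^{-1+o(1)}$. On extremal Kerr we obtain convergent series for the leading terms along the horizon and null infinity, summed over all azimuthal modes.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Introduction and background}

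This paper concerns the equation
\begin{equation}\label{wave}
\square_g\psi=0
\end{equation}
on the exterior of a Kerr black hole with mass $M$ and rotation parameter $|a|\le M$.

Price \cite{Price} predicted that waves on Schwarzschild decay like $\tau^{-3}$ at fixed radius. Angelopoulos, Aretakis and Gajic \cite{AAG18} proved this on spherically symmetric backgrounds, with an explicit coefficient and a quantitative remainder. They listed rotating and extremal black holes among the next problems. For each fixed $|a|<M$, Hintz \cite{Hintz} and Angelopoulos--Aretakis--Gajic \cite{AAG23} then showed that
\begin{equation}\label{price}
\psi=\mathfrak p\,\tau^{-3}+O_a(\tau^{-3-\eta}),\qquad \eta>0,
\end{equation}
in bounded spatial regions. Both proofs use the positivity of the surface gravity $\kappa$, and neither controls the remainder as $\kappa\to0$. This leaves two questions.
\begin{enumerate}
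\item \textbf{(The extremal law)} What replaces \eqref{price} for general solutions when $|a|=M$?
\item \textbf{(The transition)} If $\kappa$ is small and positive, from what time on is \eqref{price} valid, and what is the solution before that time?
\end{enumerate}
The physics literature has predictions for individual modes. Glampedakis and Andersson \cite{GA} found an oscillating $\tau^{-1}$ tail. Yang et al.\ \cite{Yang} described how a power law turns into ringdown near extremality. Casals, Gralla and Zimmerman \cite{CGZ} found the rate $\tau^{-1/2}$ on the extremal horizon, with growing transversal derivatives, and \cite{GZZ} describes the transient version of this growth.

Rigorous asymptotics are known on extremal Reissner--Nordstr\"om \cite{AAG20,Gaj26}. On extremal Kerr, Aretakis proved decay in axisymmetry and discovered the horizon instability \cite{Are12,Are15}. Teixeira da Costa proved mode stability \cite{TdC}. Gajic \cite{Gaj23} derived tails for a bounded set of azimuthal modes under an integrability assumption on the solution. Decay without symmetry on slowly rotating extremal Kerr--Newman was proved in \cite{FGW}.

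We answer both questions with one formula, valid for all $|a|\le M$.

\subsection{Summary of main results}

Let $\tau$ be advanced time near the horizon $r=r_+$ and retarded time near infinity. Put $\xi=r-r_++\kappa+\tau^{-1}$, in units $M=1$. The data are smooth and compactly supported, and need not vanish near the horizon.

\begin{thmx}[Uniform asymptotics]
In bounded spatial regions including the horizon, and for every $n$,
\[
\psi=\Psi+\mathfrak p\,\tau^{-3}+O\big(\tau^{-1-\eta}\xi^{-1/2}\langle\kappa\tau\rangle^{-n}+\tau^{-13/4}\big),
\]
uniformly in $|a|\le M$. The \emph{throat tail} $\Psi$ is an explicit series whose coefficients are integrals of the data. It also approximates the radiation field, with error $O(\tau^{-1-\eta})$.
\end{thmx}

\begin{thmx}[The extremal law]
If $|a|=M$, then $\tau^{1/2}\psi$ on the horizon and $\tau r\psi$ at null infinity are asymptotic to explicit sums. Each summand is $e^{-im\tau/2M}$ times an almost periodic function of $\log\tau$.
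\end{thmx}

\begin{thmx}[The transition]
For generic data, $\psi$ has size $\tau^{-1}$ away from the horizon when $1\ll\tau\ll\kappa^{-1}$. Price's law holds for $\tau\ge\kappa^{-1-\epsilon}$, with constants independent of $a$. The $j$-th transversal derivative on the horizon, $j\geq1$, grows to a maximum comparable to $\kappa^{1/2-j}$.
\end{thmx}

We do not optimize $\eta$ or the number of derivatives required of the data. Price's term is isolated only in bounded spatial regions. When $|a|=M$, the axisymmetric part of $\psi$ belongs to the remainder.

\subsection{Overview of techniques}

We prove uniform estimates for $|a|<M$ and pass to the limit. Let $\omega$ be the time frequency and $\Omega$ the angular velocity of the horizon.

\textbf{Step 1: A single barrier.} In the variable $\log(r-r_+)$ the radial potential has at most one barrier. A monotonicity argument reduces the resolvent estimate to a bound for superradiant amplification.

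\textbf{Step 2: Bounded amplification.} At high frequency the barrier is thick, even at $\omega=m\Omega$ and $|a|=M$. At bounded frequency we use mode stability. In the corner $(\kappa,\omega-m\Omega)\to0$ we use an explicit model.

\textbf{Step 3: Two frequency windows.} The resolvent estimate survives differentiation in $\omega$. Together with causality, this shows that only frequencies at distance about $\tau^{-1}$ from $0$ or $m\Omega$ affect the solution at time $\tau$. In these windows, losses polynomial in the angular frequency cost an arbitrarily small power of $\tau$. This is what allows us to sum over all modes.

\textbf{Step 4: The two tails.} The window at $m\Omega$ gives $\Psi$. The window at $0$ gives $\mathfrak p\tau^{-3}$.

\subsection{The main theorems}\label{sec:main}

\subsubsection{Notation}
Set $M=1$. After a reflection we may assume $0\le a\le1$. Put
\[
r_\pm=1\pm\sqrt{1-a^2},\quad d=r_+-r_-,\quad \kappa=\frac d{4r_+},\quad \Omega=\frac a{2r_+},\quad x=r-r_+,\quad \Delta=x(x+d).
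\]
Fix a smooth $\vartheta(x)$ with $|\vartheta|\le1$, equal to $1$ for $x\le1$ and to $-1$ for $x\ge2$. From Boyer--Lindquist coordinates define
\[
\tau=t_{\rm BL}+\int_1^x\vartheta\,\frac{r^2+a^2}\Delta\,dx,\qquad \varphi=\varphi_{\rm BL}+\int_1^x\vartheta\,\frac a\Delta\,dx .
\]
The coordinates $(\tau,x,\theta,\varphi)$ are regular at the future event horizon $x=0$. We study the forward solution of
\begin{equation}\label{forced}
(r^2+a^2\cos^2\theta)\,\square_g\psi=F,\qquad \operatorname{supp}F\subset\{|\tau|\le R,\ 0\le x\le R\},
\end{equation}
where $F$ is real and smooth up to $x=0$. The function $\tau-\int_1^x\vartheta(r^2+a^2)^{-1}dx$ has spacelike level sets and differs from $\tau$ by a bounded amount. Hence $\psi=0$ for $\tau\le-\tau_0(R)$. The Cauchy problem for \eqref{wave} with smooth compactly supported data on such a level set reduces to \eqref{forced} by a cutoff in time.

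Let $S_{m\ell}$, $\ell\ge m\ge0$, be orthonormal eigenfunctions of
\[
\Lambda^0=-\Delta_{\s^2}+\tfrac14m^2\sin^2\theta-m^2
\]
proportional to $e^{im\varphi}$, with increasing eigenvalues $\lambda^0_{m\ell}$. Put $\nu^2=\lambda^0_{m\ell}-m^2+\frac14$. We call $(m,\ell)$ \emph{slow} if $\nu^2<\frac1{64}$, and \emph{principal} if $\nu^2<0$. Slow modes have $m\ge1$ and $\ell\lesssim m$. For them we choose $\nu\in[0,\frac18)$ or $\nu=-i\mu$ with $0<\mu<m$, and set
\begin{gather*}
\alpha=\tfrac12-im+\nu,\qquad\beta=\tfrac12-im-\nu,\qquad
B_-=\frac{(-im)^\beta\Gamma(1+2\nu)}{\Gamma(\alpha)},\qquad B_+=\frac{(-im)^\alpha\Gamma(1-2\nu)}{\Gamma(\beta)},\\
Z_0=(-im)^{-2\nu}\frac{B_+^2}{B_-^2},\qquad G_d(\sigma)=d^{2\nu}\frac{\Gamma(1-\beta+\sigma/d)}{\Gamma(1-\alpha+\sigma/d)},\qquad Z=Z_0G_d,\\
\mathcal K(\sigma,x)=\int_0^\infty e^{-\sigma t}e^{-(1-\beta)d\cdot t}\,T^{\beta-1}(1+xT)^{-\alpha}\,dt,\qquad T=\frac{1-e^{-d\cdot t}}d .
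\end{gather*}
Powers are principal. If $d=0$, then $G_0=\sigma^{2\nu}$ and $T=t$. The two transfer functions are
\begin{equation}\label{transfer}
\fN(\sigma,x)=-\frac{2\nu}{1-Z}\,\frac{(-im)^\beta}{B_-^2\Gamma(\beta)}\,\mathcal K(\sigma,x),\qquad
\fF(\sigma)=\frac{2\nu}{1-Z}\,\frac Z{B_+B_-},
\end{equation}
defined by continuity if $\nu=0$.

Let $\varsigma'=\vartheta(x^{-1}+\frac12)$, with $\varsigma=\log x+\frac x2$ for $x\le1$. With $W_{im,\nu}$ Whittaker's function, put
\[
R_{m\ell}(x)=x^{-1}(-im)^{-im}W_{im,\nu}(-imx),\qquad u_{m\ell}=e^{im\varsigma}R_{m\ell}.
\]
Then $xu_{m\ell}$ has a limit of modulus one as $x\to\infty$. The data enter through
\[
c_{m\ell}=\int e^{im\Omega\tau-im\varsigma}R_{m\ell}\,\overline{S_{m\ell}}\,F\,d\tau\,dx\,dA,\qquad \mathfrak p=\frac2\pi\int F\,d\tau\,dx\,dA,
\]
where $dA=\sin\theta\,d\theta\,d\varphi$. Write $\mathcal L^{-1}$ for the inverse Laplace transform in $\sigma$, and define
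\begin{align*}
\Psi^{\rm near}&=2\Re\sum_{\rm slow}c_{m\ell}\,\frac{e^{-im\Omega\tau}}{4r_+}\,\mathcal L^{-1}[\fN(\cdot,x)]\Big(\frac\tau{4r_+}\Big)\,S_{m\ell},\\
\Psi^{\rm far}&=2\Re\sum_{\rm slow}c_{m\ell}\,\frac{e^{-im\Omega\tau}}{4r_+}\,\mathcal L^{-1}[\fF]\Big(\frac\tau{4r_+}\Big)\,u_{m\ell}(x)\,S_{m\ell}.
\end{align*}
These series converge absolutely, by Proposition \ref{prop:profile}. The throat tail $\Psi$ is $\Psi^{\rm near}$ for $x\le\tau^{-1/2}$ and $\Psi^{\rm far}$ for $x>\tau^{-1/2}$. Recall that $\xi=x+\kappa+\tau^{-1}$.

\subsubsection{Asymptotics in the full range $0\le a\le1$}

In the next two theorems $\eta>0$ is an absolute constant. The constants $C$ and $n_0$ depend only on $R,j,n$, and \emph{not on $a$}. We assume $\|F\|_{C^{n_0}}\le1$ and $\tau\ge C$.

\begin{theorem}[The throat tail]\label{thm:throat}
For every $j\ge0$,
\begin{align}
|\p_x^j(\psi-\Psi^{\rm near})|&\le C\tau^{-1-\eta}\xi^{-1/2-j}&&\text{if }0\le x\le\tau^{-1/2},\label{near}\\
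|\psi-\Psi^{\rm far}|&\le C\tau^{-1-\eta}x^{-1/2}(1+x)^{-1/2}&&\text{if }x\ge\tau^{-1/2}.\label{far}
\end{align}
\end{theorem}

\begin{theorem}[Uniform Price's law]\label{thm:price}
For every $n\ge0$ and $0\le x\le R$,
\[
|\psi-\Psi-\mathfrak p\,\tau^{-3}|\le C\big(\tau^{-1-\eta}\xi^{-1/2}\langle\kappa\tau\rangle^{-n}+\tau^{-13/4}\big).
\]
\end{theorem}

\subsubsection{The extremal law and the transition}

\begin{theorem}[Extremal Kerr]\label{thm:ext}
Let $a=1$, and write $(\alpha)_j=\Gamma(\alpha+j)/\Gamma(\alpha)$. As $\tau\to\infty$, on the horizon
\begin{multline*}
\p_x^j\psi=\frac2\tau\Re\sum_{\rm principal}c_{m\ell}S_{m\ell}e^{-im\tau/2}\,(-1)^{j+1}(\alpha)_j(\beta)_j\frac{2\nu(-im)^\beta}{B_-^2}\sum_{n\ge0}\frac{Z_0^n\,(\tau/4)^{\beta+j-2n\nu}}{\Gamma(\beta+j-2n\nu)}\\+o(\tau^{j-1/2}).
\end{multline*}
For each $x_0>0$, uniformly in $x_0\le x\le\infty$,
\[
r\psi=\frac2\tau\Re\sum_{\rm principal}c_{m\ell}S_{m\ell}e^{-im\tau/2}\,ru_{m\ell}(x)\frac{2\nu}{B_+B_-}\sum_{n\ge1}\frac{Z_0^n\,(\tau/4)^{-2n\nu}}{\Gamma(-2n\nu)}+o(\tau^{-1}).
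\]
Every mode with $\ell=m\ge2$ is principal.
\end{theorem}

\begin{theorem}[The transition]\label{thm:trans}
Fix $F$, $j\ge0$ and $x_0>0$.
\begin{enumerate}
\item Suppose that at $a=1$ we have $c_{mm}\ne0$ for some $m\ge2$. There are $c,C>0$ such that, for all $a\le1$ close to $1$ and all $C\le\tau\le c/\kappa$,
\[
\|\p_x^j\psi(\tau,0,\cdot)\|_{L^2(\s^2)}\sim\tau^{j-1/2},\qquad \|r\psi(\tau,x,\cdot)\|_{L^2(\s^2)}\sim\tau^{-1}\quad(x_0\le x\le\infty).
\]
If moreover $j\ge1$ and $a<1$, then $\sup_{\tau\ge C}\|\p_x^j\psi(\tau,0,\cdot)\|_{L^2(\s^2)}\sim\kappa^{1/2-j}$.
\item For each $\epsilon>0$, all $a<1$, $x\le R$ and $\tau\ge\max(C_\epsilon,\kappa^{-1-\epsilon})$, we have $|\psi-\mathfrak p\tau^{-3}|\le C_\epsilon\tau^{-13/4}$.
\end{enumerate}
All constants are independent of $a$.
\end{theorem}

The functionals $c_{22}$ and $\mathfrak p$ are non-trivial, so both are non-zero for generic data. When $a=0$, comparison with \cite{AAG18} identifies $\mathfrak p$ with $-8I_0^{(1)}[\psi]$, where $I_0^{(1)}$ is the time-inverted Newman--Penrose constant.

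\begin{remark}
For a principal mode, \eqref{transfer} can be expanded in powers of $Z$. The first term of $\mathcal L^{-1}[\fF](\tau/4r_+)$ is a multiple of
\[
e^{-im\kappa\tau}\Big(\frac{d}{2\sinh(\kappa\tau/2)}\Big)^{1+2\nu}.
\]
This displays the passage from a power law to the zero-damped ringdown of \cite{Yang}.
\end{remark}

\subsection{Relation with earlier work}

The closest results are Gajic's. Compared with \cite{Gaj23}, we make no integrability assumption, we sum over all $m$, and we treat all $a$ at once. Approaching $a=1$ through uniform subextremal estimates was proposed in \cite{Gaj23}. It was carried out for charged fields on Reissner--Nordstr\"om in \cite{Gaj26}, where a transient instability is also proved. The profiles stated in \cite{Gaj23} have two logarithmic frequencies per mode. Ours have infinitely many, like those in \cite{Gaj26}.

The matching of hypergeometric and Whittaker functions in Section \ref{sec:throat} is classical \cite{TP,Det,CGZ,GZZ}, and $Z=1$ is Detweiler's resonance condition. What we add there is a set of bounds uniform in $m$, $\nu$ and $\kappa$. The barrier structure of the potential, and its use for superradiant frequencies, come from Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}. The $\omega^2\log\omega$ singularity behind Price's tail is the one found in \cite{Hintz}.

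\subsection{Outline}
Section \ref{sec:setting} sets up the frequency-space problem. Sections \ref{sec:radial} and \ref{sec:throat} treat the radial equation and the throat model. The resolvent estimate is proved in Section \ref{sec:res}, and Section \ref{sec:windows} localizes to the two windows. The main theorems are proved in Sections \ref{sec:I}--\ref{sec:III}.

\section{The geometric setting}\label{sec:setting}

\subsection{The separated operator}

Since $\psi$ is real, it suffices to consider azimuthal numbers $m\ge0$. Let $u(\omega)$ and $f(\omega)$ be the transforms $\int e^{i\omega\tau}(\cdot)\,d\tau$ of the $m$-th azimuthal modes of $\psi$ and $F$. Then $Pu=f$, where
\begin{gather*}
P=\p_x\Delta\p_x-i\big(2\vartheta K\p_x+(\vartheta K)'\big)+(1-\vartheta^2)\frac{K^2}\Delta-\Lambda,\qquad \Lambda=-\Delta_{\s^2}+a^2\omega^2\sin^2\theta-2am\omega,\\
K=\omega(r^2+a^2)-am=k+2r_+\omega x+\omega x^2,\qquad k=2r_+(\omega-m\Omega).
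\end{gather*}
The quadratic form of $\Lambda$ is $\int|\p_\theta S|^2+(m/\sin\theta-a\omega\sin\theta)^2|S|^2$. So its eigenvalues satisfy $\lambda\ge0$, and $\lambda\ge m^2/4$ if $|a\omega|\le m/2$. We label them increasingly by $\ell\ge m$. We write $P_\lambda$ for the radial operator with $\lambda$ in place of $\Lambda$.

Put $z=x+d$ and $y=1/z$. For $x\ge2$, with primes denoting $\p_y$,
\begin{equation}\label{scri}
P(y\phi)=y\big[(\tilde A\phi')'-i(2\tilde B\phi'+\tilde B'\phi)-(\Lambda+d\cdot y)\phi\big],
\end{equation}
where $\tilde A=y^2(1-d\cdot y)$, $\tilde B=\omega+2r_-\omega y+k_-y^2$ and $k_-=2r_-\omega-am$.

\subsection{Norms}

For real $\omega\ne0$ set
\begin{gather*}
h=\min(1,|k|+d),\qquad g=\min(1,|\omega|),\qquad L=1+|\log h|+|\log g|,\\
N=2+|\omega|+m+\sqrt\lambda,\qquad \cN=NL,\qquad b=(x+h)(1+gx),\qquad\varrho=b/(1+x)^2 .
\end{gather*}
Thus $\varrho\sim x+h$ for $x\le1$, and $\varrho\sim y+g$ for $x\ge1$. Let $\mathcal X$ be the space of $v$ for which $(1+x)v$ is smooth on $[0,\infty]\times\s^2$, with $1/x$ as coordinate at infinity. Define
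\[
\|v\|_n=\sum_{i+j\le n}\sup_x\big\|(b\p_x)^j(b^{1/2}v)\big\|_{H^i(\s^2)},
\]
omitting the sphere for radial functions. The operator $P$ is quadratic in $\omega$. By its definition and \eqref{scri},
\begin{equation}\label{dP}
\|Pv\|_n\lesssim\langle\omega\rangle^2\|v\|_{n+2},\qquad\|(\p_\omega^iP)v\|_n\lesssim\langle\omega\rangle\|v/\varrho\|_{n+1}\quad(i=1,2).
\end{equation}
Constants, including exponents written $C$, may depend on $R$ and on the number of derivatives. They never depend on $a$ or the frequencies. We fix a smooth cutoff $\chi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\subsection{Two results from the literature}

\textbf{Mode stability.} Let $\omega\ne0$ be real and let $\lambda$ be an eigenvalue of $\Lambda$. If $a=1$, assume also $\omega\ne m/2$. Then $P_\lambda v=0$ has no non-zero solution in $\mathcal X$. For $a<1$ this is due to Shlapentokh-Rothman \cite{SR}, building on \cite{Whiting}. For $a=1$ it is due to Teixeira da Costa \cite{TdC}.

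\textbf{Decay for fixed $a<1$.} By \cite[Theorem 1.2 and its forced version in Section 4]{Hintz}, $(1+x)\psi$ and its derivatives along $\p_\tau$, $(1+x)\p_x$ and rotations are $O_a(\langle\tau\rangle^{-2})$, uniformly in $x\ge0$. We use this only to define $u(\omega)$ and identify its boundary conditions.

\section{The radial equation}\label{sec:radial}

\subsection{The two ends}

Put $X=x/h$ near the horizon, and $X=y/g$ in \eqref{scri}. In both cases the radial equation takes the form
\begin{equation}\label{end}
(\mathsf A\phi')'-i(2\mathsf B\phi'+\mathsf B'\phi)-\mathsf C\phi=\mathsf f,\qquad \mathsf A=\hat dX+X^2-eX^3 .
\end{equation}
Here $0\le\hat d,e\le2$, and $\mathsf B,\mathsf C$ are real polynomials of degree at most two, with coefficients $O(N)$ and $O(N^2)$. Moreover $\hat d+|\mathsf B(0)|\ge1$.

\begin{lemma}\label{lem:end}
There is $c_0>0$ such that the following holds on $[0,\varepsilon]$, where $\varepsilon=c_0N^{-2}$. With $\mathsf G=(\mathsf C+i\mathsf B')\phi+\mathsf f$, smooth solutions of \eqref{end} satisfy
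\begin{gather}
|\mathsf A\phi'|(X)\le\int_0^X|\mathsf G|,\qquad|\phi(X)-\phi(0)|\lesssim X\sup_{[0,X]}|\mathsf G|,\label{end0}\\
\|\phi\|_{C^j}\lesssim N^{2j}\big(\min(|\phi(0)|,|\phi(\varepsilon)|)+\|\mathsf f\|_{C^j}\big).\label{endj}
\end{gather}
For $\mathsf f=0$ there is a unique smooth solution $\phi_1$ with $\phi_1(0)=1$. It depends continuously on the coefficients, and $|\phi_1-1|\le\frac12$.
\end{lemma}

\begin{proof}
The derivative $p=\phi^{(j)}$ satisfies $\mathsf Ap''+((j+1)\mathsf A'-2i\mathsf B)p'=\mathsf G_j$. Here $\mathsf G_0=\mathsf G$ and $|\mathsf G_j|\lesssim|\mathsf f^{(j)}|+N^2\sum_{i\le j}|\phi^{(i)}|$. So $q=\mathsf A^{j+1}p'$ solves $q'-2i(\mathsf B/\mathsf A)q=\mathsf A^j\mathsf G_j$. Since $\mathsf B/\mathsf A$ is real and $\mathsf A$ increases, $|\mathsf Ap'|\le\int_0^X|\mathsf G_j|$.

If $\hat d\ge\frac12$, this gives $|p'|\lesssim\sup_{[0,X]}|\mathsf G_j|$. Otherwise $|\mathsf B|\ge\frac14$, and we integrate
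\[
p'=\frac{(\mathsf Ap')'-\mathsf G_j}{2i\mathsf B-j\mathsf A'}
\]
by parts. In both cases $|p(X)-p(0)|\lesssim\int_0^X\sup_{[0,X']}|\mathsf G_j|\,dX'$. This proves \eqref{end0}. It also proves \eqref{endj} for $j=0$, if $c_0$ is small. For $j\ge1$ use induction, Gronwall's inequality, and $(j\hat d-2i\mathsf B(0))\phi^{(j)}(0)=\mathsf G_{j-1}(0)$.

If $\hat d>0$, then $\phi_1$ is a Frobenius solution. For $\hat d=0$ it is obtained as a limit, using \eqref{endj}. Uniqueness follows from \eqref{endj}, and continuity from uniqueness and compactness.
\end{proof}

If $\hat d=0$, a second homogeneous solution is $\overline{\phi_1}\exp(2i\int\mathsf B/\mathsf A)$. For it, $X\phi'$ is unbounded.

\subsection{The potential}

Let $d>0$ and $s=\log x$. The \emph{$w$-form} of a radial function $v$ is
\[
w=z^{1/2}\exp\Big(-i\int_1^x\vartheta K/\Delta\Big)v .
\]
With primes now denoting $\p_s$, it satisfies
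\begin{equation}\label{schr}
w''+Qw=G,\qquad Q=\frac{K^2}{z^2}-\frac{\lambda x}z-\frac14+\frac{d^2}{4z^2},\qquad|G|=xz^{-1/2}|P_\lambda v|.
\end{equation}
Write $J(w)=\Im(\bar ww')$ and $\cW(w_1,w_2)=w_1w_2'-w_1'w_2$. Let $V$ and $U$ be the $w$-forms of the solutions $\phi_1$ at the horizon and $y\phi_1$ at infinity. Evaluating at the ends gives
\begin{equation}\label{flux}
J(V)=-k,\qquad J(U)=\omega .
\end{equation}

Let $I=[s_-,s_+]$ be the interval between $x=\varepsilon h$ and $y=\varepsilon g$. Then $|I|\lesssim\cN$. On $I$ we have $|Q|\lesssim N^C$, and $b/z$ lies between constant multiples of $1$ and $N^{C}$. By Lemma \ref{lem:end},
\begin{equation}\label{endvalues}
|V(s_-)|^2\sim d+\varepsilon h\lesssim h,\qquad|U(s_+)|^2\sim\varepsilon g,
\end{equation}
and $M_-=(V'/V)(s_-)$ and $M_+=(U'/U)(s_+)$ are $O(N^C)$.

\begin{lemma}\label{lem:well}
The line splits into consecutive intervals $I_l,I_b,I_r$, of which the first two may be empty. On $I_l$, $Q$ is non-negative and decreasing. On $I_b$, $Q<0$. On $I_r$, $Q$ is non-negative and increasing. Every solution of \eqref{schr} satisfies
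\begin{equation}\label{well}
\sup_I|w|\lesssim\cN^C\Big(\sum_\pm(|w|+|w'|)(s_\pm)+\|G\|_{L^1(I)}\Big).
\end{equation}
On $I\cap I_r$ the terms at $s_-$ can be omitted.
\end{lemma}

\begin{proof}
Since $K=\omega z^2+2r_-\omega z+k_-$, there is a real $e_0$ with
\[
z^3\p_zQ=2\omega^2z^4+4r_-\omega^2z^3+e_0z-2(k_-^2+d^2/4).
\]
By Descartes' rule this has exactly one positive root. Also $Q\to\infty$ as $s\to\infty$. This gives the splitting.

The energy $E=|w'|^2+Q|w|^2$ satisfies $E'=Q'|w|^2+2\Re(G\bar w')$. On $I\cap I_r$ this gives $|w'|\le\sqrt E\le\sqrt{E(s_+)}+\|G\|_{L^1}$, and we integrate to bound $w$. The argument on $I_l$ is symmetric. On $I_b$ we have $|w|''\ge-|G|$ in distributions, so $|w|$ is bounded by its end values plus $|I|\,\|G\|_{L^1}$.
\end{proof}

In particular, for homogeneous solutions, $E$ decreases on $I_l$ and increases on $I_r$. At the horizon,
\begin{equation}\label{Einf}
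Q(-\infty)=k^2/d^2,\qquad E[V](-\infty)=2k^2/d .
\end{equation}

\section{The throat}\label{sec:throat}

In this section $(m,\ell)$ is slow. The estimates are uniform when $\nu$ is treated as a free parameter, so the case $\nu=0$ follows by continuity.

\subsection{The transfer functions}

\begin{lemma}\label{lem:symbol}
The functions $\fF,\fN$ are holomorphic in $\Re\sigma>0$. For $\Re\sigma\ge0$ and $H=|\sigma|+d>0$,
\[
|\p_\sigma^i\fF|\lesssim m^CH^{-i},\qquad|\p_\sigma^i\p_x^j\fN|\lesssim m^CH^{-i}(x+H)^{\Re\nu-1/2-j}\log(2+x/H).
\]
\end{lemma}

\begin{proof}
It suffices to take $d>0$. Note that
\[
Z_0=(-im)^{2\nu}\Big(\frac{\Gamma(1-2\nu)\Gamma(\alpha)}{\Gamma(1+2\nu)\Gamma(\beta)}\Big)^2 .
\]
First let $\nu=-i\mu$. The identity $|\Gamma(\frac12+ip)|^2=\pi/\cosh\pi p$ gives
\begin{equation}\label{q}
|Z_0|=e^{-\pi\mu}\mathfrak q,\qquad\mathfrak q=\frac{\cosh\pi(m-\mu)}{\cosh\pi(m+\mu)}\le2e^{-2\pi\mu},\qquad1-\mathfrak q\gtrsim\min(1,\mu).
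\end{equation}
It also gives $|G_d|\le e^{\pi\mu}$ on the imaginary axis. As $G_d$ is bounded on the half-plane, $|Z|\le\mathfrak q$ there.

Next let $0<\nu<\frac18$. By the reflection formula, $\Gamma(\frac12+\nu+ip)/\Gamma(\frac12-\nu+ip)$ has argument $\arctan(\tan\pi\nu\tanh\pi p)$. The maximum principle gives $|\arg G_d|\le\pi\nu$ on the half-plane. Hence
\[
-4\pi\nu\le\arg Z\le-2\arctan(\tan\pi\nu\tanh\pi m)\le-c\nu .
\]
In both cases $\Theta=2\nu/(1-Z)$ satisfies $|\Theta|+|Z\Theta|\lesssim m$.

Put $\mu=0$ if $\nu$ is real. By Stirling's formula, the quantities $|B_-|$, $e^{2\pi\mu}|B_+|$ and $|(-im)^\beta/\Gamma(\beta)|$ are bounded above and below by powers of $m$. Together with \eqref{q}, this shows $|\fF|\lesssim m^C$, and that $\fN/\mathcal K=O(m^C)$.

The polygamma function of order $i\geq1$ is $O(|\zeta|^{-i})$ for $\Re\zeta\ge\frac38$. The mean value theorem therefore gives $|\p_\sigma^i\log Z|\lesssim|\nu|m^iH^{-i}$. Since
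\[
\p_\sigma\Theta=\p_\sigma(Z\Theta)=\Theta\cdot Z\Theta\cdot\frac{\p_\sigma\log Z}{2\nu},
\]
each $\sigma$-derivative of $\fF$ or $\fN/\mathcal K$ costs at most $m^CH^{-1}$.

Finally, split the integral for $\p_\sigma^i\p_x^j\mathcal K$ into smooth dyadic pieces $t\sim t_0$, and integrate by parts. For every $n$, one piece is bounded by
\[
C_nm^{C_n}\,t_0^{i+1}\,T^{-1-2\Re\nu}(x+T^{-1})^{-1/2-j-\Re\nu}\langle Ht_0\rangle^{-n},\qquad T\sim\min(t_0,d^{-1}).
\]
The pieces with $t_0\le(x+H)^{-1}$ or $t_0\ge H^{-1}$ sum geometrically. There are $O(\log(2+x/H))$ others. Each of those, and each geometric sum, is $\lesssim m^CH^{-i}(x+H)^{\Re\nu-1/2-j}$.
\end{proof}

\subsection{Matching}

Put $\sigma=-2ik$ and $\lambda^0=\lambda^0_{m\ell}$. Let $P_{\rm far}$ be $P_{\lambda^0}$ at $a=1$, $\omega=m/2$, and let
\begin{align*}
P_{\rm near}&=\p_xx(x+d)\p_x-i\big(2(k+mx)\p_x+m\big)-\lambda^0,\\
P_\flat&=\p_xx^2\p_x-i(2mx\p_x+m)-\lambda^0 .
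\end{align*}
Then $P_{\rm far}u_{m\ell}=0$, and $P_\flat$ annihilates $x^{-\alpha}$ and $x^{-\beta}$. By Euler's integral, $\mathcal K$ is a multiple of ${}_2F_1(\alpha,\beta;1+\sigma/d;-x/d)$. Hence $P_{\rm near}\fN=0$.

The connection formulas \cite[\S\S13.14, 15.8]{DLMF} give the leading parts of $u_{m\ell}$ as $x\to0$, and of $\mathcal K$ as $x\to\infty$:
\[
u^\flat=\frac{B_-x^{-\alpha}-B_+x^{-\beta}}{2\nu},\qquad
\mathcal K^\flat=\frac{\Gamma(\beta)\Gamma(2\nu)}{\Gamma(\alpha)}x^{-\beta}+\Gamma(-2\nu)G_d\,x^{-\alpha}.
\]
Let $Y$ solve $P_{\rm far}Y=0$ with leading part $Y^\flat=-x^{-\beta}/B_-$ at $0$. Substitution into \eqref{transfer} gives the matching identity
\begin{equation}\label{match}
\fN^\flat=Y^\flat+\fF\,u^\flat .
\end{equation}

Let $U_0=x^{1/2}e^{-im\varsigma}u_{m\ell}$ and $Y_0=x^{1/2}e^{-im\varsigma}Y$. They solve
\[
w''+(\tfrac14m^2x^2+m^2x-\nu^2)w=0,
\]
and $\cW(Y_0,U_0)=1$, $J(U_0)=m/2$.

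We bound them uniformly. The quantity $E=|w'|^2+(\frac14m^2x^2+m^2x+\frac1{64}+|\Im\nu|^2)|w|^2$ satisfies $E'\ge-E/4$. Starting from Lemma \ref{lem:end} at infinity, we get $|U_0|+|U_0'|\lesssim m^Cx^{-1/8}$ for $x\le1$, and bounds $m^C$ for $s\ge0$ up to $s_+$. Next, $Y_0=(\overline{U_0}+\rho U_0)/(im)$ for some constant $\rho$. Since $J(Y_0)\le0$ by our choice of $\nu$, we have $|\rho|\le1$. So $Y_0$ obeys the same bounds. Higher derivatives are bounded using the equation and Lemma \ref{lem:end}.

The variation of constants kernel of $P_\flat$, with respect to $dx'/x'$, is bounded by
\[
(x/x')^{-1/2}\,|\log(x/x')|\,\max(x/x',x'/x)^{1/8}.
\]
Integrating from $0$, respectively from $\infty$, gives for $h\le x\le1$
\begin{equation}\label{flat}
x^{1/2}\big(|u_{m\ell}-u^\flat|+|Y-Y^\flat|\big)\lesssim m^Cx^{7/8},\qquad x^{1/2}|\fN-\fN^\flat|\lesssim m^CL\,h/x .
\end{equation}
The same bounds hold after applying powers of $x\p_x$.

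Given a smooth $f_0(x)$ supported in $[0,R]$, put $G_0=x^{1/2}e^{-im\varsigma}f_0$ and
\[
c=\int_\R U_0G_0\,ds,\qquad u_{\rm p}=x^{-1/2}e^{im\varsigma}\Big(U_0\int_{-\infty}^sY_0G_0+Y_0\int_s^\infty U_0G_0\Big).
\]
Then $P_{\rm far}u_{\rm p}=f_0$, and $u_{\rm p}$ is a multiple of $u_{m\ell}$ for $x\ge R$. For $x\le1$ we have $x^{1/2}|u_{\rm p}-cY|\lesssim m^Cx^{1/4}\sup|f_0|$, and likewise for derivatives.

\begin{lemma}\label{lem:quasi}
Let $d>0$ and $h\le x_*\le\frac12$. The function
\[
\tilde u=\chi(x/x_*)\,c\,\fN+(1-\chi(x/x_*))\,(u_{\rm p}+c\,\fF\,u_{m\ell})
\]
belongs to $\mathcal X$, and
\[
\|P_{\lambda^0}\tilde u-f_0\|_n\lesssim m^CL\,(x_*^{1/4}+hx_*^{-9/8})\,\|f_0\|_{C^{n+2}}.
\]
The two expressions being glued agree on $x\sim x_*$ up to the same error. On bounded $x$-intervals, the bound also holds with $(c,u_{\rm p},f_0)$ replaced by $(1,Y,0)$ and the norm of $f_0$ omitted.
\end{lemma}

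\begin{proof}
Here $g\sim1$. Measure operators by their coefficients with respect to $b\p_x$ and the weight $b^{1/2}$.

For $x\le2x_*$ we have $P_{\lambda^0}-P_{\rm near}=O(m^Cx_*)$, and $\fN$ is $O(m^CL)$ by Lemma \ref{lem:symbol}. The omitted source $\chi f_0$ has norm $O(x_*^{1/2})$.

For $x_*\le x\le1$ we have $P_{\lambda^0}-P_{\rm far}=O(m^Ch/x)$, and it acts on a function of weighted size $m^Cx^{-1/8}$. For $x\ge1$ the difference is $O(m^Ch)$, by \eqref{scri}.

The commutator with the cutoff acts on the difference of the two expressions. By \eqref{match} and \eqref{flat}, this difference has weighted size $m^C(x_*^{1/4}+Lh/x_*)$.
\end{proof}

\begin{proposition}\label{prop:profile}
For $\tau\ge1$ and every $n$, with $\|F\|_{C^{n_0}}\le1$ and $n_0$ large,
\begin{align*}
|\p_x^j\Psi^{\rm near}|&\lesssim\tau^{-1}\xi^{-1/2-j}\langle\kappa\tau\rangle^{-n}\log(2+x\tau)\qquad(x\le1),\\
|\Psi^{\rm far}|&\lesssim\tau^{-1}\langle\kappa\tau\rangle^{-n}x^{-5/8}(1+x)^{-3/8}.
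\end{align*}
Each summand obeys these bounds with an extra factor $m^{-p}$, for any prescribed $p$.
\end{proposition}

\begin{proof}
Invert the Laplace transform at time $t=\tau/4r_+$ along $\Re\sigma=1/t$. Integrate by parts $n+2$ times and use Lemma \ref{lem:symbol}. The losses are powers of $m$. They are absorbed by $c_{m\ell}$, which decays faster than any power of $m$ for smooth $F$.
\end{proof}

\section{The uniform resolvent estimate}\label{sec:res}

In this section $a<1$, $\omega\ne0$ is real, and $\lambda$ is an eigenvalue of $\Lambda$.

\subsection{Superradiant amplification}

The superradiant frequencies are those with $k\omega<0$, that is, $0<\omega<m\Omega$. Write $V=\ain\overline U+\aout U$. By \eqref{flux},
\begin{equation}\label{amp}
\omega(|\aout|^2-|\ain|^2)=|k| .
\end{equation}

\begin{lemma}\label{lem:amp}
Fix $C_1$. For superradiant frequencies with $|k|\ge\cN^{-C_1}h$,
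\[
\sup_I|V|\lesssim\cN^C\omega^{1/2}|\aout|,\qquad|\aout|\lesssim|\ain| .
\]
\end{lemma}

\begin{proof}
We have $h\le\cN^{C_1}\omega|\aout|^2$ by \eqref{amp}. The first bound then follows from \eqref{endvalues} and \eqref{well}.

\emph{Tunnelling.} The function $K$ vanishes at some $x_0>0$, and $Q<0$ there. So $I_b=(s_1,s_2)$ is non-empty, and it is bounded by \eqref{Einf}. Let $w_0$ be the homogeneous solution with $w_0(s_1)=1$, $w_0'(s_1)=0$, and put $D=w_0'(s_2)$. If $Q\le-\gamma^2$ on an interval of length $l$, convexity gives $D\ge\gamma\sinh\gamma l$. Expanding $V$ in the real fundamental system at $s_1$ gives
\[
D\,|J(V)|=\big|\Im\big(V'(s_1)\overline{V'(s_2)}\big)\big| .
\]
Since $Q>0$ on $[s_+,\infty)$, we have $s_+\in I_r$. Hence $|V'(s_2)|^2\le E[V](s_+)\lesssim N^C\omega|\aout|^2$.

We also have $|V'(s_1)|^2\lesssim N^C|k|$. If $|k|\le d$, this follows from \eqref{Einf}. If $|k|\ge d$, then $Q>0$ on $(-\infty,s_-]$ for small $c_0$, and $E[V](s_-)\lesssim N^Ch\lesssim N^C|k|$. Therefore
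\begin{equation}\label{tunnel}
1-\frac{|\ain|^2}{|\aout|^2}=\frac{|k|}{\omega|\aout|^2}\lesssim\frac{N^C}{D^2}.
\end{equation}

\emph{Large $N$.} Here $\lambda\ge m^2/4$, so $N\sim\sqrt\lambda$. We have $K=\omega(x-x_0)(2r_++x+x_0)$ and $\omega x_0^2\le m$. Let $x_1=x_0+cd$, with $c>0$ small. On $[x_1,(1+c)x_1]$ we have $0\le x-x_0\le\min(x,cz)$. Hence $K^2\lesssim c\,m^2xz$, and so $K^2\le\lambda xz/2$ if $c$ is small enough. Also $x/z\ge c/(1+c)$. Thus $Q\le-c'\lambda$ on an interval of fixed length, and $D$ grows exponentially in $N$. By \eqref{tunnel}, the claim holds for $N\ge N_0$.

\emph{Bounded $N$.} Suppose $\ain/\aout\to0$ along a sequence. We may assume that $m,\ell$ are fixed and $a,\omega,\lambda$ converge. By \eqref{tunnel}, $D$ stays bounded.

If $\omega\to0$, then $Q\le-\frac18$ on arbitrarily long intervals at large $x$, so $D\to\infty$. If neither $\omega$ nor $h$ tends to $0$, then $U$ and $V$ converge by Lemma \ref{lem:end}. Their limits are proportional, which contradicts mode stability.

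So $h\to0$. Then $a\to1$, $\omega\to m/2$, $\lambda=\lambda^0_{m\ell}+O(h)$, and $Q\to\frac14m^2x^2+m^2x-\nu^2$ locally uniformly. If $\nu^2>0$, then again $D\to\infty$.

If $\nu^2\le0$, let $\tilde u$ be the homogeneous function of Lemma \ref{lem:quasi} with $x_*=h^{1/2}$. Let $\tilde w$ be its $w$-form and $\tilde G=\tilde w''+Q\tilde w$. Both $\tilde u$ and $\phi_1$ are smooth at the horizon, so $\cW(V,\tilde w)\to0$ as $s\to-\infty$. Hence
\[
|\cW(V,\tilde w)(s_+)|\le\int_{-\infty}^{s_+}|V\tilde G|\,ds\lesssim L^Ch^{1/8}\sup_I|V|=o(|\aout|).
\]
Here the part $s\le s_-$ is bounded using $|\phi_1|\le2$ and $h\lesssim|V(s_-)|^2$. On the other hand, up to unimodular factors and $o(1)$ errors, $V/\aout$ equals $U_0$ near $s_+$ and $\tilde w$ equals $Y_0+\fF U_0$. Since $\fF$ is bounded and $\cW(Y_0,U_0)=1$, we get $|\cW(V,\tilde w)(s_+)|/|\aout|\to1$. This is a contradiction.
\end{proof}

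\subsection{The estimate for one mode}

\begin{proposition}\label{prop:mode}
For radial $v\in\mathcal X$ we have $\|v\|_n\lesssim\cN^C\|P_\lambda v\|_n$.
\end{proposition}

\begin{proof}
At each end, subtract from $v$ the multiple of the smooth homogeneous solution with the same boundary value, and apply Lemma \ref{lem:end}. This shows that the $w$-form of $v$ satisfies
\[
(w'-M_\pm w)(s_\pm)=\beta_\pm,\qquad\cD:=|\beta_+|+|\beta_-|+\|G\|_{L^1(I)}\lesssim\cN^C\|P_\lambda v\|_0 .
\]
It suffices to prove $A:=\sup_I|w|\lesssim\cN^C\cD$. Derivatives are then bounded by \eqref{schr} on $I$, and by \eqref{endj} at the ends.

Write $w_\pm=w(s_\pm)$. Lemma \ref{lem:well} and integration of $J(w)'$ give
\begin{gather}
A\lesssim\cN^C(|w_+|+|w_-|+\cD),\label{Abound}\\
\omega\frac{|w_+|^2}{|U(s_+)|^2}+k\frac{|w_-|^2}{|V(s_-)|^2}=O(A\cD).\label{balance}
\end{gather}
By \eqref{endvalues}, the coefficient of $|w_+|^2$ has modulus $\gtrsim1$, and that of $|w_-|^2$ has modulus $\gtrsim|k|/h$.

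\emph{Case 1: $|k|\le\cN^{-C_1}h$}, with $C_1$ large. Then $h\sim d$, and $\epsilon=|k|/d\lesssim\cN^{-C_1}$. On $I_l\cup I_b$ we have $Q\le\epsilon^2$. We also have $|V|'\ge-\epsilon\sqrt{2d}$ there, by \eqref{Einf} on $I_l$ and by convexity of $|V|$ on $I_b$. So, if $s_-\notin I_r$,
\[
|w|'(s_-)\ge-C\epsilon A-\cD,\qquad|w|''\ge-\epsilon^2A-|G|\quad\text{on }I\setminus I_r .
\]
Integrate twice, and use the one-sided bound of Lemma \ref{lem:well} on $I_r$. This gives $A\lesssim\cN^C(|w_+|+\cD+\epsilon A)$. By \eqref{balance}, $|w_+|^2\lesssim A\cD+\epsilon A^2$. The exponent $C$ here is independent of $C_1$. We fix $C_1$ so large that the terms with $\epsilon$ are absorbed.

\emph{Case 2: $|k|\ge\cN^{-C_1}h$ and $k\omega>0$.} The two terms in \eqref{balance} have the same sign, and \eqref{Abound} gives the claim.

\emph{Case 3: $|k|\ge\cN^{-C_1}h$ and $k\omega<0$.} Integrating $\cW(V,w)'=VG$ over $I$ gives
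\[
|w_+|\,|\cW(V,U)|\le|U(s_+)|\,\cD\,\sup_I|V| .
\]
Since $|\cW(V,U)|=2\omega|\ain|$, Lemma \ref{lem:amp} yields $|w_+|\lesssim\cN^C\cD$. Now \eqref{balance} bounds $w_-$, and \eqref{Abound} gives the claim.
\end{proof}

\subsection{Regularity in $\omega$}

Expand in eigenfunctions of $\Lambda$ at the given $\omega$. Powers of $\lambda$ are controlled by angular derivatives and powers of $\langle\omega\rangle$. Hence for each $n$ there is $n'$ with
\begin{equation}\label{res}
\|v\|_n\lesssim(\langle\omega\rangle L)^C\|Pv\|_{n'},\qquad v\in\mathcal X .
\end{equation}

\begin{proposition}\label{prop:reg}
The transform $u(\omega)$ is a smooth $\mathcal X$-valued function of $\omega\ne0$. For all $i,n,p$ there is $n_0$ such that
\[
\|\p_\omega^iu\|_n\lesssim\min(h,g)^{-i}L^C\langle\omega\rangle^{-p}\langle m\rangle^{-p}\|F\|_{C^{n_0}} .
\]
\end{proposition}

\begin{proof}
By the decay result of Section \ref{sec:setting}, $u$ is smooth up to $x=0$, and $zu$ and $y\p_y(zu)$ are bounded at infinity. Near infinity each angular component solves the homogeneous equation. By the remark after Lemma \ref{lem:end}, it is a multiple of $y\phi_1$. So each component lies in $\mathcal X$, and summing Proposition \ref{prop:mode} gives $u\in\mathcal X$.

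Applying \eqref{res} to difference quotients shows smoothness in $\omega$, and
\[
P\p_\omega^iu=\p_\omega^if-i\,(\p_\omega P)\p_\omega^{i-1}u-\tbinom i2(\p_\omega^2P)\p_\omega^{i-2}u,
\]
where $i$ is the integer index. Now use induction, \eqref{dP}, the bound $\varrho\gtrsim\min(h,g)$, and the rapid decay of $f$ in $\omega$ and $m$.
\end{proof}

\section{The frequency windows}\label{sec:windows}

Until further notice $a<1$. Fix a small $\delta>0$, let $\tau$ be large, and put $\zeta=\tau^{-1+\delta}$. We assume $\|F\|_{C^{n_0}}\le1$, with $n_0$ as large as needed in terms of $\delta$. We write $A\la B$ for $A\le C_\delta\tau^{C\delta}B$, where the exponent $C$ is independent of $\delta$. The parameter $\delta$ is chosen last.

\subsection{Localization}

The \emph{window} at $\omega_*$ is $\mathcal A(\omega_*)=\{\tau^{-1-\delta}\le|\omega-\omega_*|\le2\zeta\}$. For a large integer $n_1$ put
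\[
\mathcal T[v]=\frac1{2\pi}\int e^{-i\omega\tau}(1-e^{2i\omega\tau})^{n_1}(1-e^{2i(\omega-m\Omega)\tau})^{n_1}v(\omega)\,d\omega,
\]
and let $\mathcal T_{\omega_*}[v]$ be $\mathcal T$ applied to $1_{\mathcal A(\omega_*)}\chi((\omega-\omega_*)/\zeta)v$.

Suppose that $v$ is the transform of a distribution that vanishes before time $-\tau_0$ and is smooth at large times. Then $\mathcal T[v]$ is the value of this distribution at $\tau>\tau_0$. Indeed, every other term in the expanded product is a value at a time $\le-\tau$.

This applies to the solution. It applies to each summand of the profiles, which is causal by Lemma \ref{lem:symbol}. It also applies to $\frac12\omega^2\log(-i\omega)$, whose inverse transform is $\tau^{-3}$ for $\tau>0$ and zero for $\tau<0$.

\begin{lemma}\label{lem:loc}
Evaluate $\p_x^j$ of the solution or of $\Psi^{\rm near}$ at a point with $x\le1$. Alternatively, evaluate $(1+x)$ times the solution or $\Psi^{\rm far}$ at a point with $x\ge\tau^{-1/2}$. Up to errors $O(\tau^{-10})$ the following hold.
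\begin{enumerate}
\item The modes $m>\tau^\delta$ can be discarded.
\item For the solution, $\mathcal T=\mathcal T_0$ if $m=0$ or $d\ge\zeta$. If $m\ge1$ and $d\le\tau^{-3/4}$, then $\mathcal T=\mathcal T_0+\mathcal T_{m\Omega}$.
\item For the profiles, $\mathcal T=\mathcal T_{m\Omega}$, and this vanishes if $d\ge\zeta$. For $\omega^2\log(-i\omega)$, $\mathcal T=\mathcal T_0$.
\item If $v$ is holomorphic on $|\omega-\omega_*|\le4\zeta$ and bounded there by a fixed power of $\tau$, then $\mathcal T_{\omega_*}[v]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pointwise quantities are bounded by $\min(h,g)^{-1/2-j}\|u\|_{j+2}$. For the profiles we use Lemma \ref{lem:symbol} instead.

On $|\omega-\omega_*|\le\tau^{-1-\delta}$, the factor $(\tau|\omega-\omega_*|)^{n_1}$ removes the singularity and gains $\tau^{-\delta n_1}$. Away from the windows we have $\min(h,g)\gtrsim\zeta$, and $H\gtrsim\zeta$ for the profiles. By Proposition \ref{prop:reg} and Lemma \ref{lem:symbol}, each integration by parts there gains $(\tau\zeta)^{-1}=\tau^{-\delta}$. Cauchy's estimates give the same gain in part 4. Part 1 follows from the rapid decay in $m$.
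\end{proof}

From now on $m\le\tau^\delta$ and $\omega$ lies in a window. Norms taken at two frequencies of one window are equivalent in the sense of $\la$.

Call $v$ \emph{tame} if $\|v\|_n\la1$ for all $n$. Call it \emph{small} if $\|v\|_n\la\tau^{-\eta}$ for all $n$, with an absolute constant $\eta>0$. This constant may decrease a fixed number of times below. We use four facts.
\begin{itemize}
\item $u$ is tame. Its components with $\ell>\tau^\delta$ are smaller than any prescribed power of $\tau^{-1}$. So we may assume $N\lesssim\tau^\delta$.
\item If $v$ is tame and $\|v\|_0\la\tau^{-\eta}$, then $v$ is small, by interpolation.
\item If $v\in\mathcal X$ and $Pv$ is small, then $v$ is small, by \eqref{res}.
\item If $Q\le-\gamma^2$ on $[s_1,s_2]$, then $|w|''\ge\gamma^2|w|-|G|$ there, and hence
\begin{equation}\label{max}
|w(s)|\le\sum_{i=1,2}e^{-\gamma|s-s_i|}|w(s_i)|+\frac1{2\gamma}\int_{s_1}^{s_2}e^{-\gamma|s-s'|}|G|\,ds' .
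\end{equation}
\end{itemize}

\subsection{The far barrier at low frequency}

In this subsection $\tau^{-1-\delta}\le|\omega|\lesssim\zeta$. Put $\hat y=\min(1,y+\tau^{-1})$. Call a positive function $\fw(\hat y)$ \emph{admissible} if
\[
\fw(\hat y_1)\lesssim\fw(\hat y_2)\max(\hat y_1/\hat y_2,\hat y_2/\hat y_1)^{7/5}.
\]
We write $v=O(\fw)$ if $|(b\p_x)^j(b^{1/2}v)|\la\fw$ for all $j$.

\begin{lemma}\label{lem:weight}
Let $1\le\ell\le\tau^\delta$, let $v\in\mathcal X$ be radial, and let $\fw$ be admissible. If $P_\lambda v=O(\fw)$, then $v=O(\fw)$.
\end{lemma}

\begin{proof}
Put $y_1=\tau^{-1+2\delta}$, $y_0=\tau^{-3\delta}$ and $\gamma=29/20$. Since $\lambda\ge2-o(1)$, we have $Q\le-\frac94+o(1)\le-\gamma^2$ for $y_1\le y\le y_0$. Let $A_1$ and $A_0$ be the suprema of $b^{1/2}|v|$ over $y\le y_1$ and $y\ge y_0$. As $\gamma>7/5$, \eqref{max} gives
\begin{equation}\label{mid}
|w|\la\fw+(y_1/y)^\gamma A_1+(y/y_0)^\gamma A_0\qquad(y_1\le y\le y_0).
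\end{equation}
By the equation, $w'$ obeys the same bound.

Apply Proposition \ref{prop:mode} to $\chi(y/(\mathfrak my_1))v$, where $\mathfrak m=\tau^{C_2\delta}$, and estimate the commutator by \eqref{mid}. The term $A_1$ reappears with a factor $\lesssim\tau^{C\delta}\mathfrak m^{-\gamma}$, where $C$ is independent of $C_2$. For large $C_2$ it is absorbed, leaving
\[
A_1\la\fw(y_1)+(y_1/y_0)^\gamma A_0 .
\]
Cutting off to $y\ge y_0/\mathfrak m$ gives, in the same way, $A_0\la\fw(y_0)+(y_1/y_0)^\gamma A_1$.

Divide these inequalities by $\fw(y_1)$ and $\fw(y_0)$. The cross terms then carry a factor $\la\tau^{-1/20}$, and are absorbed. So $A_i\la\fw(y_i)$, and \eqref{mid} gives the bound for $j=0$. Derivatives are estimated locally by \eqref{schr} and \eqref{endj}.
\end{proof}

\begin{lemma}\label{lem:holder}
In the window at $0$, $|zu|\la1$ for $x\ge1$, and
\[
\big|zu(y)-zu|_{y=0}\big|\la y^{1/2}+\tau^{-1/2}.
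\]
\end{lemma}

\begin{proof}
For $\ell\ge1$, Lemma \ref{lem:weight} with $\fw=\hat y^{7/5}$ gives $|zu|\la\hat y^{9/10}$.

For $\ell=m=0$ we have $\lambda=O(\omega^2)$ and $\tilde B'=O(\omega)$. Put $\phi=zu$. The first inequality in \eqref{end0} holds throughout the source-free region, and gives $|\p_y\phi|\lesssim(1+g/y)\sup_{[0,y]}|\phi|$. On $y\le\varepsilon g$ we use the second inequality instead. Together they give
\[
|\phi(y)-\phi(0)|\lesssim(y+gL)\sup_{[0,y]}|\phi| .
\]
For a small fixed $y'$ this implies $\sup_{[0,y']}|\phi|\lesssim|\phi(y')|\la1$. The claim follows.
\end{proof}

\section{Asymptotics I: The throat tail}\label{sec:I}

We prove Theorem \ref{thm:throat}. We use the window at $0$ for all $m$. If $m\ge1$ and $d\le\tau^{-3/4}$, we also use the window at $m\Omega$.

Call a window \emph{degenerate} if its centre is $m\Omega$ and $d\le\tau^{-3/4}$. This includes the case $m=0$. In a degenerate window $h\lesssim\tau^{-3/4}$, and in the other windows $h\gtrsim\tau^{-3/4}$.

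In a degenerate window, let $\Pi$ be the projection onto the slow $S_{m\ell}$. In the other windows let $\Pi=0$. In a degenerate window $\Lambda-\Lambda^0$ is multiplication by a smooth function of size $\la h$. So $[P,\Pi]u$ is always small.

\subsection{The modes that are not slow}

\begin{proposition}\label{prop:fast}
Let $v=(1-\Pi)u$, and let $\omega,\omega'$ lie in the same window. Then $v(\omega)-v(\omega')$ is small. In the window at $0$, moreover, $|zu(\omega)-zu(\omega')|\la\tau^{-\eta}$ for $x\ge1$.
\end{proposition}

\begin{proof}
Suppose first that the window is degenerate. Each component $\langle v,S_{m\ell}\rangle$ solves $P_{\lambda^0}\langle v,S_{m\ell}\rangle=\langle f,S_{m\ell}\rangle$ up to an error $\la h$. For the non-slow modes, on $\tau^{-2/3}\le x\le\tau^{-1/3}$, the potential of $P_{\lambda^0}$ is
\[
Q=-\nu^2+O\big(N^2(x+h/x)\big)\le-\tfrac1{256},
\]
and $|G|\la\tau^{-1/6}$. By \eqref{max}, $|w|\la\tau^{-1/96}$ for $x\sim\tau^{-1/2}$. Also $\chi(x\tau^{1/2})f$ has norm $\la\tau^{-1/4}$. Hence $P(\chi(x\tau^{1/2})v)$ is small, and so is $\chi(x\tau^{1/2})v$.

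We claim that $\zeta v/\varrho$ is small in every window. It is tame, since $\zeta\la\varrho$. Where $\varrho\gtrsim\tau^{-3/4}$, it is $\la\tau^{-1/4}$ in the weighted norm. The remaining set lies near the horizon in a degenerate window, or near infinity in the window at $0$. The first case was just treated. In the second, Lemma \ref{lem:holder} gives $b^{1/2}|u|\la\hat y^{1/2}$. This proves the claim.

Now, up to a small term,
\[
P(\omega)\big(v(\omega)-v(\omega')\big)=(1-\Pi)\big(f(\omega)-f(\omega')\big)-\big(P(\omega)-P(\omega')\big)v(\omega').
\]
By \eqref{dP} and the claim, the right side is small. Hence so is $v(\omega)-v(\omega')$.

In the window at $0$ we have $\Pi=0$. What we have proved gives $|zu(\omega)-zu(\omega')|\la\tau^{-\eta}\hat y^{-1/2}$ for $x\ge1$. Use this for $y\ge\tau^{-\eta}$. For smaller $y$, compare with $y=\tau^{-\eta}$ using Lemma \ref{lem:holder}. This gives the last assertion, with $\eta/2$ in place of $\eta$.
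\end{proof}

\subsection{The slow modes}

Consider a degenerate window with $m\ge1$. Apply Lemma \ref{lem:quasi} with $x_*=\tau^{-1/2}$ and $f_0=\langle f(m\Omega),S_{m\ell}\rangle$. Then $c=c_{m\ell}$, and the error is $\la\tau^{-1/8}$.

Sum the resulting functions $\tilde uS_{m\ell}$ over the slow $\ell$. The operator $P$ maps this sum to $\Pi f(m\Omega)$, up to a small term. The same is true of $\Pi u$. Their difference is therefore small. Hence, up to small terms,
\begin{equation}\label{slow}
\Pi u=\begin{cases}\sum_\ell c_{m\ell}\,\fN(\sigma,x)\,S_{m\ell},&x\le\tau^{-1/2},\\[1mm]
\sum_\ell\big(u_{\rm p}+c_{m\ell}\,\fF(\sigma)\,u_{m\ell}\big)S_{m\ell},&x\ge\tau^{-1/2}.\end{cases}
\end{equation}
Here $\sigma=-4ir_+(\omega-m\Omega)$, and $u_{\rm p}$ does not depend on $\omega$.

\subsection{Proof of Theorem \ref{thm:throat}}

By Proposition \ref{prop:fast} and \eqref{slow}, in each window $u$ is a sum of three terms:
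\begin{itemize}
\item the transform of the $m$-th part of the profile, present only in the window at $m\Omega$ with $m\ge1$;
\item a term independent of $\omega$;
\item a small term.
\end{itemize}
By Lemma \ref{lem:loc}, the first reproduces the profile and the second is negligible.

For $x\le1$, the $j$-th derivative of the third term is $\la\tau^{-\eta}(x+h)^{-1/2-j}\la\tau^{-\eta}\xi^{-1/2-j}$. For $x\ge1$ the third term is $\la\tau^{-\eta}x^{-1}$. In the window at $0$ this uses the last assertion of Proposition \ref{prop:fast}.

The windows have length $O(\tau^{-1+\delta})$, and there are $O(\tau^\delta)$ values of $m$. Choosing $\delta$ small proves \eqref{near} and \eqref{far}, with constants independent of $a<1$.

Now fix $F$ and let $a\to1$. The coefficients of \eqref{forced} converge smoothly on compact subsets of $\{x\ge0\}$. By finite-time energy estimates, so do the forward solutions. The functions $\fN$ and $\fF$ converge in $\Re\sigma>0$, with the uniform bounds of Lemma \ref{lem:symbol}. By the proof of Proposition \ref{prop:profile}, the profiles and their $x$-derivatives converge pointwise. So the estimates hold for $a=1$ as well. \qed

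\section{Asymptotics II: Price's tail}\label{sec:II}

We prove Theorem \ref{thm:price}. Let $\eta$ be as in Theorem \ref{thm:throat}, and put $\delta_0=\eta/(2n+2)$. If $d\le\tau^{-1+\delta_0}$, then $\langle\kappa\tau\rangle^n\lesssim\tau^{\eta/2}$. In that case Theorem \ref{thm:throat} gives the claim with $\eta/2$.

So assume $d\ge\tau^{-1+\delta_0}$. Then $a<1$, and $\Psi=O(\tau^{-10})$ by Proposition \ref{prop:profile}. We must show that
\begin{equation}\label{goal}
\psi=\mathfrak p\tau^{-3}+O(\tau^{-13/4})\qquad(x\le R).
\end{equation}
Take $\delta\ll\delta_0$. By Lemma \ref{lem:loc}, only the window at $0$ matters.

For $m=0$, let $\Pi_0(\omega)$ be the projection onto the lowest eigenspace of $\Lambda$. This eigenvalue is simple and isolated, so $\Pi_0$ is holomorphic for small $|\omega|$. For $m\ge1$ put $\Pi_0=0$.

\subsection{The modes $\ell\ge1$}

Let $v=(1-\Pi_0)u$. Fix $j_0\ge3/\delta_0$. Take nodes $\omega_0\in\mathcal A(0)$ and $\omega_i=(2+i)\zeta$ for $1\le i\le j_0$. Define the admissible weights
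\[
\fw_j=d^{-j}\hat y^{7/5}+\begin{cases}\hat y^{7/5-j},&j\le2,\\ \tau^{j-14/5}\,\hat y^{-7/5},&j\ge3.\end{cases}
\]
Since $d,\hat y\ge\tau^{-1}$, they satisfy $(d^{-1}+\hat y^{-1})\fw_{j-1}\lesssim\fw_j$.

We claim that each $j$-th divided difference of $v$ at consecutive nodes is $O(\fw_j)$. Components with $\ell>\tau^\delta$ are negligible, because the nodes are $\zeta$-separated. For $j=0$ the claim is Lemma \ref{lem:weight}.

For the induction step, relabel the nodes as $\omega_0,\dots,\omega_j$. Leibniz's rule gives
\begin{align*}
P(\omega_0)v[\omega_0,\dots,\omega_j]&=((1-\Pi_0)f)[\omega_0,\dots,\omega_j]-\sum_{i=1,2}P[\omega_0,\dots,\omega_i]\,v[\omega_i,\dots,\omega_j],\\
\Pi_0(\omega_0)v[\omega_0,\dots,\omega_j]&=-\sum_{i\ge1}\Pi_0[\omega_0,\dots,\omega_i]\,v[\omega_i,\dots,\omega_j],
\end{align*}
where terms with $i>j$ are absent. The divided differences of $P$ cost $\varrho^{-1}\la d^{-1}+\hat y^{-1}$, as in \eqref{dP}. So both right sides are $O(\fw_j)$. The second identity controls the lowest mode. The first identity and Lemma \ref{lem:weight} control the others. This proves the claim.

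By Newton's interpolation formula, $v(\omega_0)$ is a polynomial in $\omega_0$ plus $O(\zeta^{j_0}\fw_{j_0})$. The polynomial is negligible by Lemma \ref{lem:loc}. For $x\le R$ we have $b^{-1/2}\lesssim d^{-1/2}\le\tau^{1/2}$ and $\zeta^{j_0}\fw_{j_0}\la\tau^{-14/5}$. So $v$ contributes
\begin{equation}\label{high}
\la\zeta\,\tau^{1/2-14/5}\la\tau^{-33/10}.
\end{equation}

\subsection{The mode $\ell=0$}

Now $K=\omega(r^2+a^2)$. The eigenvalue is $\lambda=O(\omega^2)$, and the eigenfunction is $S=(4\pi)^{-1/2}+O(\omega^2)$. Both are holomorphic near $\omega=0$. Fix $x_1=R+2$.

\emph{The region $x\ge x_1$.} Let $\mathsf R=z^{-1/2}w$ be the Boyer--Lindquist radial function. Put
\[
\tilde r=\Big(\int_r^\infty\Delta^{-1}dr\Big)^{-1}=r-1+O(r^{-1}),
\]
and let $\tilde r_1$ be its value at $x_1$. Then $\Delta\p_r=\tilde r^2\p_{\tilde r}$, and $\rho=\tilde r\mathsf R$ solves
\[
\p_{\tilde r}^2\rho+\omega^2(1+p)\rho=0,\qquad p=\frac{K^2-\lambda\Delta}{\omega^2\tilde r^4}-1=\frac4{\tilde r}+p_2(\tilde r)+O\Big(\frac{\omega^2}{\tilde r^2}\Big).
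\]
Here $p_2=O(\tilde r^{-2})$ is independent of $\omega$, and the bounds can be differentiated in $\tilde r$.

For the outgoing solution write $\p_{\tilde r}\rho/\rho=i\omega+e$. The Riccati equation for $e$, with $e\to0$ at infinity, is equivalent to
\[
e(\tilde r)=\int_{\tilde r}^\infty e^{2i\omega(r'-\tilde r)}\big(\omega^2p(r')+e(r')^2\big)\,dr' .
\]
The term containing $p$ is $O(\omega^2L/(1+|\omega|\tilde r))$. The equation is a contraction on functions obeying such a bound, and the quadratic term is $O(|\omega|^3L^2)$. Evaluating the term containing $p$ gives
\[
e(\tilde r_1)=-4\omega^2\log(-i\omega)+\text{const}\cdot\omega^2+O(|\omega|^3L^2).
\]
The ingoing radial function $\tilde v=\exp(i\int_1^xK/\Delta)\mathsf R$ therefore satisfies $\Delta\p_x\tilde v=\mathcal M\tilde v$ at $x_1$, with
\begin{equation}\label{DtN}
\mathcal M=\mathcal M_{\rm reg}-4\tilde r_1^2\,\omega^2\log(-i\omega)+O(|\omega|^3L^2).
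\end{equation}
Here $\mathcal M_{\rm reg}=-\tilde r_1+O(\omega)$ is a polynomial in $\omega$.

\emph{The region $x\le x_1$.} Here $\tilde v$ differs from $\langle u,S\rangle$ by an entire factor $1+O(\omega)$. Let $\tilde f$ be the corresponding source. Smoothness at the horizon gives
\[
\Delta\p_x\tilde v(x)=\int_0^x\exp\Big(2i\int_{x'}^x\frac K\Delta\Big)\big((\lambda+iK')\tilde v+\tilde f\big)(x')\,dx' .
\]
For complex $|\omega|\le cd$, with $c$ small, the exponential is $O((x/x')^{1/2})$. Hence $|\p_x\tilde v|\lesssim z^{-1}(|\omega|\sup|\tilde v|+\sup|\tilde f|)$.

Iteration produces two solutions that are holomorphic in this disc: a homogeneous solution $v_1$ with $v_1(0)=1$, and an inhomogeneous solution $v_0$ with $v_0(0)=0$. They satisfy
\begin{gather*}
v_1=1+O(\omega\log\tau),\qquad v_0=O(\log\tau),\\
\Delta\p_xv_1(x_1)=O(\omega),\qquad\Delta\p_xv_0(x_1)=\int\tilde f|_{\omega=0}\,dx+O(\omega\log\tau).
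\end{gather*}
The boundary condition gives $\tilde v=v_0+\mathsf c(\mathcal M)v_1$, where
\[
\mathsf c(\mathcal M)=-\frac{\Delta\p_xv_0-\mathcal Mv_0}{\Delta\p_xv_1-\mathcal Mv_1}\bigg|_{x_1}.
\]
For $\mathcal M=-\tilde r_1+O(\omega)$ the denominator is $\tilde r_1+O(\omega\log\tau)$, and
\[
\p_{\mathcal M}\mathsf c=-\tilde r_1^{-2}\int\tilde f|_{\omega=0}\,dx+O(\omega\log^2\tau).
\]
Now $v_0+\mathsf c(\mathcal M_{\rm reg})v_1$ is holomorphic on $|\omega|\le4\zeta$. Inserting \eqref{DtN}, and using $(4\pi)^{-1}\int F=\mathfrak p/8$, we obtain
\[
\Pi_0u=(\text{holomorphic})+\tfrac12\mathfrak p\,\omega^2\log(-i\omega)+O(|\omega|^3\log^C\tau)
\]
uniformly on $[0,x_1]$. By Lemma \ref{lem:loc}, the contribution of $\Pi_0u$ differs from $\mathfrak p\tau^{-3}$ by an amount $\la\tau^{-4}$. Together with \eqref{high}, this proves \eqref{goal} once $\delta$ is small. \qed

\section{Asymptotics III: The extremal law and the transition}\label{sec:III}

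\subsection{Proof of Theorem \ref{thm:ext}}

For $d=0$ we have $Z=Z_0\sigma^{2\nu}$ and
\[
\p_x^j\mathcal K(\sigma,0)=(-1)^j(\alpha)_j\Gamma(\beta+j)\sigma^{-\beta-j}.
\]
For a principal mode, $|Z|\le\mathfrak q<1$ on the half-plane. We expand $(1-Z)^{-1}$ in \eqref{transfer} and use $\mathcal L^{-1}[\sigma^{-p}]=t^{p-1}/\Gamma(p)$ for $t>0$. This gives the series in the theorem.

These series converge geometrically. For the horizon series, $|\p_p\log|\Gamma(j+\frac12+ip)||\le\pi/2$. By \eqref{q}, the ratio of consecutive terms is then at most $\mathfrak q$. For the other series, $|\Gamma(ip)|^{-2}=p\sinh(\pi p)/\pi$. So its $n$-th term is at most $n\mathfrak q^{n-1}$ times its first.

Now consider a slow mode that is not principal. For $|\sigma|\le1$, the bounds of Lemma \ref{lem:symbol} for $\fF$ and $\p_x^j\fN(\sigma,0)$ hold with $\Re\nu$ replaced by $0$ and with an extra factor tending to zero as $\sigma\to0$. This factor is $O(|\sigma|^\nu)$ if $\nu>0$. If $\nu=0$, it comes from $\Theta=-(\log\sigma+\text{const})^{-1}$. Such a mode therefore contributes $o(\tau^{j-1/2})$ on the horizon and $o(\tau^{-1})$ to $r\psi$. By Proposition \ref{prop:profile} and dominated convergence, so does the sum of all such modes. The two formulas now follow from Theorem \ref{thm:throat}.

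Finally, testing $\Lambda^0$ with the spherical harmonic of degree $\ell=m$ gives $\lambda^0_{mm}\le m+m^2/4$. For $m\ge2$ this yields
\begin{equation}\label{mu}
-\nu^2\ge\tfrac34m^2-m-\tfrac14\ge\tfrac34 ,
\end{equation}
so the mode is principal. \qed

\subsection{Proof of Theorem \ref{thm:trans}}

Part 2 follows from Theorem \ref{thm:price} and Proposition \ref{prop:profile}, since there $\kappa\tau\ge\tau^{\epsilon/(1+\epsilon)}$. The upper bounds in part 1 follow from Theorem \ref{thm:throat} and Proposition \ref{prop:profile}.

For the lower bounds, project onto $S_{mm}$. By \eqref{q} and \eqref{mu}, $\mathfrak q<1/100$. So for $d=0$ each of the two series has modulus at least half that of its first term. The moduli of the first terms are non-zero multiples of $\tau^{j-1/2}$ and $\tau^{-1}$, once the prefactor $\tau^{-1}$ is included. Also $|ru_{mm}|$ is bounded below on $[x_0,\infty]$, because $J(U_0)\ne0$.

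For $d>0$,
\[
\p_x^j\mathcal K(\sigma,0)=(-1)^j(\alpha)_j\Gamma(\beta+j)\,d^{-\beta-j}\frac{\Gamma(1-\beta+\sigma/d)}{\Gamma(1+j+\sigma/d)}.
\]
Put $t=\tau/4r_+$, so that $d\cdot t=\kappa\tau$. On the line $\Re\sigma=1/t$, with $\kappa\tau\le1$, Stirling's formula applies to this expression and to $G_d$. Both equal their $d=0$ values times $1+O(d/|\sigma|)$, and the error can be differentiated in $\sigma$. As in Proposition \ref{prop:profile}, the inverse Laplace transforms differ from those for $d=0$ by $O(\kappa\tau)\,t^{j-1/2}$ and $O(\kappa\tau)\,t^{-1}$.

The coefficient $c_{mm}$ is continuous in $a$. So the lower bounds hold for the profiles when $\kappa\tau\le c$ and $a$ is close to $1$. For $\tau\ge C$ they dominate the remainders in Theorem \ref{thm:throat}.

Finally let $j\ge1$. Taking $\tau=c/\kappa$ gives the lower bound $\kappa^{1/2-j}$ for the supremum. The matching upper bound follows from $\tau^{-1}(\kappa+\tau^{-1})^{-1/2-j}\le\kappa^{1/2-j}$. \qed

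\end{document}
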